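\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\op}{\mathrm{op}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{cthm}{Comparison theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\begin{document}

\title{The Maurey--Pisier theorem under a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorem of Maurey and Pisier (1976) on the equivalence of random sums in a Banach space of finite cotype is extended to dependent coefficients. If the coefficients are centred and orthonormal, and their joint law satisfies a Poincar\'e inequality, then the expected norm of the sum is comparable to that of the Gaussian sum, with constants independent of the number of terms. No convexity or product structure is assumed, and finite cotype is necessary. The proof rests on a new inequality, by which a subgaussian vector of small covariance has small expected norm in any space of finite cotype. It also covers subgaussian orthonormal systems and spin systems with a spectral gap.
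\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper connects two ways of generalizing Khintchine's inequality for a random sum $\sum X_ix_i$. The first keeps the coefficients $X_i$ independent and lets the $x_i$ be vectors of a Banach space $E$. Here the basic result is due to Maurey and Pisier~\cite{MP}. If $E$ has finite cotype, then all nondegenerate, centred, identically distributed coefficients with enough moments give sums of comparable expected norm. Without finite cotype, even Gaussian and Rademacher sums are inequivalent.

The second replaces independence by a geometric or functional-analytic property of the law of $X=(X_1,\ldots,X_n)$. If $X$ is subgaussian, Talagrand's theorem~\cite{Tal} bounds the sum by the Gaussian one in every norm. If $X$ is isotropic and log-concave, the two sums agree up to a factor $\sqrt{\log n}$ in each direction. This goes back to Eldan and Lehec~\cite{EL} and to Bizeul and Klartag~\cite{BK}; see Brazitikos~\cite{Bra} for the sharp form and recent refinements. If $X$ only satisfies a Poincar\'e inequality, there is a developed theory for sums of matrices \cite{ABY,GKS,HT}, whose proofs depend on trace inequalities.

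One is led to ask whether the Maurey--Pisier theorem itself remains true when independence is replaced by a spectral gap. For uniform measures on convex bodies, the possibility that a cotype condition removes the logarithms was raised by V.~Milman; see~\cite{CGS}. We do not know of a place where the question is stated for general measures. We answer it affirmatively in that generality.

\medskip

Let us fix the hypotheses. A real Banach space $E$ has \emph{cotype} $q\in[2,\infty)$ with constant $c_q$ if
\begin{equation*}
  \Big(\sum_i\|x_i\|^q\Big)^{1/q}\le c_q\,\E\Big\|\sum_i\varepsilon_ix_i\Big\|
\end{equation*}
for all finite families in $E$, where the $\varepsilon_i$ are independent random signs. Given $x_1,\ldots,x_n\in E$, we write
\begin{equation}\label{eq:seminorm}
  \|u\|:=\Big\|\sum_{i=1}^n u_ix_i\Big\|_E,\qquad u\in\R^n,
\end{equation}
and reserve $|u|$ for the Euclidean norm. The letter $G$ always denotes a standard Gaussian vector in $\R^n$.

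A square integrable random vector $X$ in $\R^n$ satisfies the \emph{Poincar\'e inequality} with parameter $\lambda>0$ if
\begin{equation}\label{eq:Poincare}
  \Var f(X)\le\lambda^2\,\E|\nabla f(X)|^2
\end{equation}
for all bounded smooth $f:\R^n\to\R$ with bounded gradient. It is \emph{isotropic} if $\E X=0$ and $\Cov X=I$. It is \emph{$\sigma$-subgaussian} if $\E e^{\pair{u}{X}}\le e^{\sigma^2|u|^2/2}$ for all $u\in\R^n$; this forces $\E X=0$ and $\Cov X\le\sigma^2I$.

\begin{notation}
Except where the necessity of cotype is discussed, $\|\cdot\|$ is a seminorm of the form \eqref{eq:seminorm}, and $E$ has cotype $q$. Constants $C$, which may change from line to line, depend only on $q$ and $c_q$. We abbreviate $a\le Cb$ to $a\lesssim b$. Two exponents are fixed throughout:
\begin{equation*}
  \gamma:=\frac{1}{q(4q+3)},\qquad\theta:=\frac{\gamma}{8}.
\end{equation*}
\end{notation}

Our main result reads as follows.

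\begin{cthm}\label{thm:main}
Let $X$ be centred and satisfy \eqref{eq:Poincare}. Then
\begin{equation*}
  \E\|X\|\le C\lambda\,\E\|G\|.
\end{equation*}
If $X$ is isotropic, then also
\begin{equation*}
  \E\|G\|\le C\lambda^{1+1/\theta}\,\E\|X\|.
\end{equation*}
\end{cthm}

The assumption on the Banach space cannot be relaxed.

\begin{corollary}
Each of the following conditions on a Banach space $E$ is equivalent to finite cotype. In both, the constant $K$ is to work for all $n$, all $x_1,\ldots,x_n\in E$, and all isotropic $X$ satisfying \eqref{eq:Poincare} with $\lambda=2$:
\begin{equation*}
  \text{\rm(i)}\quad\E\|X\|\le K\,\E\|G\|;\qquad\qquad
  \text{\rm(ii)}\quad\E\|G\|\le K\,\E\|X\|.
\end{equation*}
\end{corollary}

\begin{proof}
Finite cotype gives both conditions by Comparison theorem~\ref{thm:main}. A space without finite cotype contains the spaces $\ell_\infty^n$ uniformly~\cite{MP}. In $\ell_\infty^n$, the Gaussian mean has order $\sqrt{\log n}$. Independent two-sided exponential coordinates of variance one give order $\log n$, and independent centred uniform coordinates of variance one give order $1$. Both product laws satisfy \eqref{eq:Poincare} with $\lambda=2$.
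\end{proof}

Most of the work goes into the next inequality. Talagrand's theorem gives no improvement for a subgaussian vector whose covariance is much smaller than its subgaussian constant. In $\ell_\infty^n$ there is none, as one sees by keeping each coordinate of $G$ independently with a small fixed probability. Finite cotype produces a power gain.

\begin{cthm}\label{thm:small}
There is a positive definite matrix $A$ with $\tr A\le4$, depending only on the seminorm, such that every $1$-subgaussian vector $D$ satisfies
\begin{equation*}
  \E\|D\|\le C\big(\E\pair{AD}{D}\big)^{\theta}\,\E\|G\|.
\end{equation*}
In particular, $\E\|D\|\lesssim\|\Cov D\|_{\op}^{\theta}\,\E\|G\|$.
\end{cthm}

We make no claim that $\theta$ is optimal; the example just mentioned, now in $\ell_q^n$, shows that it cannot exceed $1/q$. The inequality also reverses Talagrand's bound for subgaussian orthonormal systems. The behaviour of such systems in general norms has been studied by Bourgain and Lewko~\cite{BL} and by Pisier~\cite{Pi17}.

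\begin{cthm}\label{thm:ons}
If $X$ is isotropic and $\sigma$-subgaussian, then
\begin{equation*}
  \sigma^{-1-1/\theta}\,\E\|G\|\lesssim\E\|X\|\lesssim\sigma\,\E\|G\|.
\end{equation*}
\end{cthm}

Only the left-hand inequality is new. For $K$-convex spaces it can be deduced from the boundedness of the Gaussian projection, but finite cotype does not provide that tool.

There is also a discrete version of the main result. For $x\in\{-1,1\}^n$, let $x^{(i)}$ be $x$ with its $i$th sign reversed.

\begin{cthm}\label{thm:spin}
Let $X$ take values in $\{-1,1\}^n$, let $\lambda\ge1$, and suppose that
\begin{equation}\label{eq:spinGap}
  \Var f(X)\le\lambda^2\sum_{i=1}^n\E\big(f(X^{(i)})-f(X)\big)^2
\end{equation}
for all $f:\{-1,1\}^n\to\R$. Then $\E\|X-\E X\|\lesssim\lambda\,\E\|G\|$. If $\Cov X\ge s^2I$ with $s>0$, then also $\E\|X-\E X\|\gtrsim s(s/\lambda)^{1+1/\theta}\,\E\|G\|$.
\end{cthm}

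\begin{remark}
In a Banach lattice of finite cotype, the upper bound of Comparison theorem~\ref{thm:main} follows from moment bounds for the scalar variables $\pair{u}{X}$. Such bounds do not suffice in general. Let $g,g'$ be independent standard Gaussian vectors in $\R^k$. The random matrix $g\otimes g'$ is isotropic, and its normalized linear functionals have uniformly exponential tails. Its expected Schatten $q$-norm has order $k$, whereas that of a Gaussian matrix has order $k^{1/2+1/q}$. For $2<q<\infty$ the ratio is unbounded, although this Schatten class has cotype $q$.
\end{remark}

We close the introduction with some laws to which the results apply. Inequality \eqref{eq:Poincare} is stable under products, Lipschitz maps and bounded perturbations of the logarithm of the density, so it holds for many measures that are neither log-concave nor subgaussian. By the recent solutions of the Kannan--Lov\'asz--Simonovits problem (see \cite{BaKa} and the references in \cite{Bra}), it also holds with an absolute constant for isotropic log-concave laws. Condition \eqref{eq:spinGap} follows from a spectral gap for the heat-bath dynamics, which is known for many Ising models at high temperature; see for instance~\cite{EKZ}. None of these facts is used in the proofs of the comparison theorems.

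\section{Outline of the argument and its relation to earlier work}

The spectral gap enters only at the end. Take $\lambda=1$, and let $P$ be the Markov operator that adds a standard Gaussian vector to $X$ and then resamples $X$ given the result. This is the proximal sampler, whose contraction under \eqref{eq:Poincare} is known~\cite{CCSW}. It is used for Gaussian comparison of log-concave vectors in~\cite{Bra}. Writing $\iota(x)=x$, we have
\begin{equation*}
  X=\sum_{k=0}^\infty P^k(\iota-P\iota)(X).
\end{equation*}
Every term is $1$-subgaussian, and the $k$th has covariance at most $4^{-k}I$. Comparison theorem~\ref{thm:small} is what makes the series summable in norm.

The proof of that theorem starts from Gaussian vectors with a random covariance. For independent diagonal entries, the required estimate is the improved contraction principle of Maurey and Pisier~\cite{MP}. For arbitrary diagonal entries, see Hyt\"onen and Veraar~\cite[Lemma~3.1]{HV}. Section~\ref{sec:contraction} proves a version for noncommuting covariances. A minimax argument, as in Pietsch's factorization theorem, then supplies the matrix $A$. We arrange that $A=\sum_j2^{-j}Q_j$ for mutually orthogonal projections $Q_j$.

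Section~\ref{sec:nearby} treats vectors $D=\E[W|\mathscr F]$, where the Gaussian vector $W$ is close, in the quadratic form $A$, to a Gaussian vector independent of $\mathscr F$. Under a conditional independence assumption on the blocks $Q_j$, adding $D$ to independent Gaussian noise hardly increases the expected norm. The same is then true for the sum of many copies of $D$, and cotype forces $D$ to be small.

A general subgaussian vector is not given in this form. We therefore turn to its norming functional $\xi$, and observe $\xi$ through Gaussian noise of size $2^{-i}$, $i\in\Z$. The resulting estimation errors are controlled by $\E\|G\|$. This estimate, reproved in Section~\ref{sec:channel}, comes from Zadik's proof of the majorizing measure theorem~\cite{Zad}; related formulas for the Gaussian width are due to Pathak and Zhivotovskiy~\cite{PZ}.

There are now two scale parameters, the noise level $i$ and the block $j$. The central estimate, in Section~\ref{sec:decay}, says that the errors decay geometrically as $j-i\to+\infty$. We fix $j-i$, split the levels into arithmetic progressions, and replace $\xi$ at each level by a conditionally independent copy. This is a form of the decoupling of tangent sequences~\cite{McC}; the splitting of scales that precedes it is as in Hyt\"onen's treatment of singular integrals~\cite{Hyt}. No decoupling inequality is needed here, and hence no UMD assumption. The copies serve to produce the conditional independence required in Section~\ref{sec:nearby}.

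In Section~\ref{sec:small}, the pairs with large $j-i$ are handled by this decay, and the others by the small covariance of $D$. The lower bounds are derived in Section~\ref{sec:reverse}. There the Mehler semigroup isolates the first Gaussian chaos, as in Pisier's work on Sidon systems~\cite{Pi17}, and Comparison theorem~\ref{thm:small} controls the remainder.

\section{A contraction principle for random covariances}\label{sec:contraction}

All statements are trivial for the zero seminorm, so from now on we normalize
\begin{equation*}
  \E\|G\|=1.
\end{equation*}
Cotype will be used only in the following form. If $D_1,\ldots,D_m$ are independent copies of a centred integrable vector $D$, then Jensen's inequality and symmetrization give
\begin{equation}\label{eq:cotype}
  m^{1/q}\,\E\|D\|\le\E\Big(\sum_{i=1}^m\|D_i\|^q\Big)^{1/q}
  \le2c_q\,\E\Big\|\sum_{i=1}^mD_i\Big\|.
\end{equation}

For a positive semidefinite matrix $\Gamma$, put $\ell(\Gamma):=\E\|\Gamma^{1/2}G\|$. The function $\ell$ is continuous and homogeneous of degree $1/2$. It is also increasing, because adding an independent centred vector increases the expected norm. In particular $\ell(\Gamma)\le1$ for $0\le\Gamma\le I$.

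\begin{lemma}\label{lem:contraction}
Every random matrix $0\le\Gamma\le I$ satisfies $\E\ell(\Gamma)\lesssim\|\E\Gamma\|_{\op}^{1/(2q)}$.
\end{lemma}

\begin{proof}
Let $\phi(\delta)$ be the supremum of $\E\ell(\Gamma)$ over random $0\le\Gamma\le I$ with $\E\Gamma\le\delta I$. Put $a:=1/(2q)$ and $K:=\sup_{\delta>0}\delta^{-a}\phi(\delta)$. If $\|\cdot\|\le L|\cdot|$, then $\phi(\delta)\le\min\{1,L\sqrt{n\delta}\}$. Thus $K$ is finite, and we must bound it in terms of $q$ and $c_q$.

Fix $\delta\le1$ and an admissible $\Gamma$. Take copies $\Gamma_1,\ldots,\Gamma_m$ of $\Gamma$ and standard Gaussian vectors $G_1,\ldots,G_m$, all independent. Define contractions by
\begin{equation*}
  R_1:=I,\qquad R_{i+1}:=R_i(I-\Gamma_i)^{1/2},
\end{equation*}
so that $R_i$ is independent of $\Gamma_i$, and split
\begin{equation}\label{eq:split}
  \sum_{i=1}^m\Gamma_i^{1/2}G_i
  =\sum_{i=1}^mR_i\Gamma_i^{1/2}G_i+\sum_{i=1}^m(I-R_i)\Gamma_i^{1/2}G_i.
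\end{equation}
Given the $\Gamma_i$, the first sum on the right is Gaussian with covariance
\begin{equation*}
  \sum_{i=1}^mR_i\Gamma_iR_i^*=I-R_{m+1}R_{m+1}^*\le I.
\end{equation*}
The mean of this covariance is at most $m\delta I$. Hence the expected norm of that sum is at most $\phi(m\delta)$.

The $i$th term of the second sum has conditional covariance
\begin{equation*}
  \Lambda_i=(I-R_i)\Gamma_i(I-R_i)^*\le4I.
\end{equation*}
By independence, $\E R_i=S^{i-1}$, where $S:=\E(I-\Gamma)^{1/2}$ satisfies $(1-\delta)I\le S\le I$. Therefore
\begin{equation*}
  \E\Lambda_i\le\delta\,\E(2I-R_i-R_i^*)=2\delta(I-S^{i-1})\le2m\delta^2I,
\end{equation*}
and the expected norm of this term is at most $2\phi(m\delta^2)$.

Applying \eqref{eq:cotype} to \eqref{eq:split} and taking the supremum over $\Gamma$, we obtain
\begin{equation*}
  m^{2a}\phi(\delta)\le2c_q\big(\phi(m\delta)+2m\phi(m\delta^2)\big),
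\end{equation*}
and so
\begin{equation*}
  \delta^{-a}\phi(\delta)\le2c_qm^{-a}(1+2m\delta^a)K.
\end{equation*}
Fix the least $m$ with $2c_qm^{-a}\le1/4$. If $2m\delta^a\le1$, the right side is at most $K/2$. For all other $\delta>0$ we have $\delta^{-a}\phi(\delta)\le\delta^{-a}\le2m$. Thus $K\le\max\{K/2,2m\}$, which gives $K\le2m$.
\end{proof}

The operator norm can be replaced by a single linear functional.

\begin{proposition}\label{prop:density}
There are mutually orthogonal projections $Q_j$, $j\in\Z$, with sum $I$, such that $A:=\sum_j2^{-j}Q_j$ has trace at most $4$ and
\begin{equation*}
  \E\ell(\Gamma)\lesssim\big(\tr(A\,\E\Gamma)\big)^{1/(2q+1)}
\end{equation*}
for every random matrix $0\le\Gamma\le I$.
\end{proposition}

\begin{proof}
The pairs $(p,M)=(\E\ell(\Gamma),\E\Gamma)$ form a compact convex set $\mathscr K$, namely the convex hull of the graph of $\ell$ over $\{0\le\Gamma\le I\}$. By Lemma~\ref{lem:contraction}, each of them satisfies
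\begin{equation*}
  p\le C\big(\epsilon+\epsilon^{1-2q}\|M\|_{\op}\big)\qquad\text{for all }\epsilon>0.
\end{equation*}
Now $\|M\|_{\op}$ is the maximum of $\tr(BM)$ over $B\ge0$ with $\tr B=1$. The minimax theorem gives one such matrix $B_\epsilon$ for which
\begin{equation*}
  p\le C\big(\epsilon+\epsilon^{1-2q}\tr(B_\epsilon M)\big)\qquad\text{for all }(p,M)\in\mathscr K.
\end{equation*}
The matrix $B:=n^{-1}I+\sum_{k\ge1}2^{-k}B_{2^{-k}}$ is positive definite and has trace $2$. Round its eigenvalues up to integer powers of $2$, and call the result $A$. Then $B\le A\le2B$. With $\tau:=\tr(AM)\le4$, it follows that $p\le C(\epsilon+\epsilon^{-2q}\tau)$ for all $\epsilon=2^{-k}$, $k\ge1$. Optimizing over $k$ finishes the proof.
\end{proof}

The matrix $A$ and the projections $Q_j$ are now fixed, and we write $|u|_A^2:=\pair{Au}{u}$. Only finitely many $Q_j$ are nonzero.

\section{Nearby Gaussian vectors}\label{sec:nearby}

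We shall use the Gaussian Poincar\'e inequality of Maurey and Pisier \cite[Theorem~2.2]{Pi86}. It holds for every seminorm, and says that a Lipschitz map $v:\R^n\to\R^n$ with derivative $v'$ satisfies
\begin{equation}\label{eq:MPineq}
  \E\|v(G)-\E v(G)\|\le\frac{\pi}{2}\,\E\,\ell\big(v'(G)v'(G)^*\big).
\end{equation}
The first lemma shows that a small centred perturbation, acting separately on each block, cannot lower the Gaussian mean of a convex function by much.

\begin{lemma}\label{lem:descent}
Let $\psi:\R^n\to\R$ be convex, with $|\psi(x)-\psi(y)|\le\|x-y\|$. Let $V$ be a centred square integrable vector such that the pairs $(Q_jG,Q_jV)$, $j\in\Z$, are independent. Then, for all $\beta>0$,
\begin{equation*}
  \E\psi(G)\le\E\psi(G+V)+\beta\,\E|V|_A^2+C\beta^{-1/(4q+2)}.
\end{equation*}
\end{lemma}

\begin{proof}
By mollification we may assume that $\psi$ is smooth. Let $H_j$ be the range of $Q_j$. Consider the Hilbert space of maps $v(x)=\sum_jv_j(Q_jx)$, where each $v_j:H_j\to H_j$ is square integrable and has mean zero for the standard Gaussian measure. On this space the functional
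\begin{equation*}
  J(v):=\E\psi\big(G+v(G)\big)+\beta\,\E|v(G)|_A^2
\end{equation*}
is convex, continuous and coercive. Let $v$ be a minimizer. By the independence assumption, $\E[V|G]=\sum_j\E[Q_jV|Q_jG]$ defines a competitor. Jensen's inequality then gives
\begin{equation*}
  \E\psi(G)-\E\|v(G)\|\le J(v)\le\E\psi(G+V)+\beta\,\E|V|_A^2.
\end{equation*}
It remains to estimate $\E\|v(G)\|$.

The function $\psi_j(y):=\E\psi\big(y+(I-Q_j)(G+v(G))\big)$ is smooth and convex on $H_j$. Varying $v_j$ among maps of mean zero shows that
\begin{equation*}
  \nabla\psi_j\big(x+v_j(x)\big)+2^{1-j}\beta\,v_j(x)
\end{equation*}
is almost everywhere constant on $H_j$. Since $\nabla\psi_j$ is monotone, all $x,y$ in a set of full measure satisfy
\begin{equation*}
  |v_j(x)-v_j(y)|^2\le-\pair{v_j(x)-v_j(y)}{x-y}.
\end{equation*}
Hence $v_j$ has a $1$-Lipschitz version, and almost everywhere $|v_j'h|^2\le-\pair{v_j'h}{h}$ for all $h\in H_j$. Summing over an orthonormal basis gives $\tr(v_j'v_j'^*)\le-\tr v_j'$.

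The matrix $\Gamma:=v'(G)v'(G)^*$ is block diagonal and satisfies $0\le\Gamma\le I$. Gaussian integration by parts and $\tr A\le4$ yield
\begin{equation}\label{eq:traceSmall}
  \tr(A\,\E\Gamma)\le-\sum_j2^{-j}\,\E\tr v_j'(Q_jG)
  =-\E\pair{AG}{v(G)}\le2\big(\E|v(G)|_A^2\big)^{1/2}.
\end{equation}
From $J(v)\le J(0)$ and \eqref{eq:MPineq} we get
\begin{equation*}
  \beta\,\E|v(G)|_A^2\le\E\|v(G)\|\le\frac{\pi}{2}\,\E\ell(\Gamma)\le\frac{\pi}{2}.
\end{equation*}
So the right side of \eqref{eq:traceSmall} is at most $3\beta^{-1/2}$. By Proposition~\ref{prop:density},
\begin{equation*}
  \E\|v(G)\|\le\frac{\pi}{2}\,\E\ell(\Gamma)\lesssim\beta^{-1/(4q+2)}.\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop:coupling}
Let $G$ and $W$ be standard Gaussian vectors on one probability space, not necessarily jointly Gaussian, and let $\mathscr F$ be a $\sigma$-algebra independent of $G$. Suppose that the pairs $(Q_jG,Q_jW)$, $j\in\Z$, are conditionally independent given $\mathscr F$. If $\E|W-G|_A^2\le\epsilon$, where $\epsilon>0$, then
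\begin{equation*}
  \E\big\|\E[W|\mathscr F]\big\|\lesssim\epsilon^{\gamma}.
\end{equation*}
\end{proposition}

\begin{proof}
Put $D:=\E[W|\mathscr F]$. Since $\E\|D\|\le1$, we may assume that $\epsilon\le1$. The vector $V:=W-G-D$ is conditionally centred, and $\E|V|_A^2\le\epsilon$. Fix $x\in\R^n$. Apply Lemma~\ref{lem:descent} conditionally on $\mathscr F$, with
\begin{equation*}
  \psi(y)=\|x+D+y\|,\qquad\beta=\epsilon^{-(4q+2)/(4q+3)},
\end{equation*}
and take expectations. Writing $\eta:=\epsilon^{1/(4q+3)}$, we find
\begin{equation*}
  \E\|x+D+G\|\le\E\|x+W\|+C\eta=\E\|x+G\|+C\eta.
\end{equation*}
Here $D$ and $G$ are independent, and $x$ is arbitrary. The inequality can thus be iterated with independent copies $D_i$ of $D$:
\begin{equation*}
  \E\Big\|\sum_{i=1}^mD_i\Big\|\le\E\Big\|\sum_{i=1}^mD_i+G\Big\|\le1+Cm\eta.
\end{equation*}
Taking $m=\lceil1/\eta\rceil$ in \eqref{eq:cotype} gives $\E\|D\|\lesssim\eta^{1/q}=\epsilon^\gamma$.
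\end{proof}

\section{A functional observed through noise}\label{sec:channel}

Let $T\subset\R^n$ be the compact convex set for which $\|u\|=\max_{y\in T}\pair{u}{y}$. Let $\xi$ be any random vector with values in $T$, and let $B$ be an independent standard Brownian motion in $\R^n$. Define
\begin{equation*}
  Y_s:=s\xi+B_s,\qquad a(s):=\E[\xi\,|\,Y_u,\ u\le s],\qquad e(s):=\E|\xi-a(s)|^2.
\end{equation*}
The function $e$ is nonincreasing. For $i\in\Z$, put
\begin{equation*}
  \mathscr G_i:=\sigma(Y_u:u\le4^i),\qquad\xi_i:=a(4^i),\qquad e_i:=e(4^i).
\end{equation*}
The next estimate is a form of the area identity of~\cite{Zad}. We include the short argument.

\begin{lemma}\label{lem:area}
We have $\sum_{i\in\Z}2^ie_i\le4$.
\end{lemma}

\begin{proof}
For $x\in T$ and $g\in\R^n$, let
\begin{equation*}
  \Phi(t):=\max_{y\in T}\Big(\pair{g}{y-x}-\frac t2|y-x|^2\Big),\qquad t\ge0.
\end{equation*}
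This function is convex, Lipschitz and nonnegative. For $t>0$ the maximizer $y_t$ is the point of $T$ nearest to $x+g/t$, and $-\frac12|y_t-x|^2$ is a subgradient of $\Phi$ at $t$. Consequently
\begin{equation*}
  \frac12\int_0^\infty|y_t-x|^2\ud t\le\Phi(0)=\|g\|-\pair{g}{x}.
\end{equation*}
Take $x=\xi$ and an independent $g=G$. The pair $(\xi,\xi+G/t)$ has the law of $(\xi,Y_{t^2}/t^2)$, and conditional expectation minimizes the mean square error. Hence $e(t^2)\le\E|y_t-\xi|^2$, and
\begin{equation*}
  \sum_i2^{i-1}e_i\le\int_0^\infty e(t^2)\ud t\le2\,\E\|G\|=2.\qedhere
\end{equation*}
\end{proof}

Two classical facts from filtering theory will be needed. The first is Duncan's formula~\cite{Dun} for the mutual information:
\begin{equation}\label{eq:Duncan}
  \mathrm I\big(\xi;(Y_u)_{u\le s}\big)=\frac12\int_0^se(u)\ud u.
\end{equation}
The second is the innovation theorem; see \cite[Chapter~7]{LS}.

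\begin{lemma}\label{lem:innovation}
Let $\zeta$ be a bounded random vector, $\mathscr G$ a $\sigma$-algebra, and $\widetilde B$ a standard Brownian motion independent of $\sigma(\zeta)\vee\mathscr G$. Put $Z_t:=t\zeta+\widetilde B_t$ and $\hat\zeta_t:=\E[\zeta\,|\,\mathscr G\vee\sigma(Z_u:u\le t)]$. Then
\begin{equation*}
  \widetilde B_t+\int_0^t(\zeta-\hat\zeta_u)\ud u
\end{equation*}
is a standard Brownian motion independent of $\mathscr G$.
\end{lemma}

\begin{proof}
The process equals $Z_t-\int_0^t\hat\zeta_u\ud u$. It is a continuous martingale for the filtration $\mathscr G\vee\sigma(Z_u:u\le t)$, starts at zero, and has quadratic variation $tI$. L\'evy's characterization applies.
\end{proof}

\section{Decay away from the diagonal}\label{sec:decay}

Keep the notation of Section~\ref{sec:channel}. We split the sum in Lemma~\ref{lem:area} according to the difference between the block and the noise level:
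\begin{equation*}
  b_r:=\sum_{i\in\Z}2^i\,\E|Q_{i+r}(\xi-\xi_i)|^2.
\end{equation*}

\begin{proposition}\label{prop:decay}
For every $T$-valued $\xi$ and every integer $r\ge0$, we have $b_r\lesssim2^{-\gamma r/2}$.
\end{proposition}

\begin{proof}
Fix $r\ge1$; we estimate $b_{r-1}$. Fix also a residue class modulo $r$, and let $\mathscr I$ be the finite set of its elements $i$ with $Q_{i+r}\ne0$. Enlarge the probability space to carry uniform variables $U_i$ on $[0,1]$, standard Brownian motions $B^i$ for $i\in\mathscr I$, and a standard Gaussian vector $G'$. These are independent of each other and of $(\xi,Y)$.

\emph{The copies of $\xi$.} Use $U_i$ to draw a sample $\eta_i$ from the conditional law of $\xi$ given $\mathscr G_{i+r}$. Thus $\eta_i$ is measurable for $\mathscr G_{i+r}\vee\sigma(U_i)$. Given $\mathscr G_{i+r}$, the vectors $\eta_i$ and $\xi$ are independent and identically distributed, so
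\begin{equation}\label{eq:copyClose}
  \E|\eta_i-\xi|^2=2e_{i+r}.
\end{equation}
Observe $\eta_i$ through the new noise $B^i$, starting from the coarser information $\mathscr G_i$:
\begin{equation*}
  Y^i_t:=2^it\eta_i+B^i_t,\qquad
  z_i(t):=\eta_i-\E\big[\eta_i\,\big|\,\mathscr G_i\vee\sigma(Y^i_u:u\le t)\big].
\end{equation*}
Jointly with $(Y_u)_{u\le4^i}$, the pair $(\eta_i,Y^i)$ has the same law as the pair formed by $\xi$ and the process $t\mapsto2^{-i}(Y_{4^i(1+t)}-Y_{4^i})$. Hence $z_i(t)$ has the law of $\xi-a(4^i(1+t))$. For $0\le t\le1$ this gives
\begin{equation}\label{eq:zBounds}
  \E|z_i(t)|^2\le e_i,\qquad
  \E|Q_{i+r}z_i(t)|^2\ge\E|Q_{i+r}(\xi-\xi_{i+1})|^2.
\end{equation}

\emph{The Gaussian coupling.} By Lemma~\ref{lem:innovation},
\begin{equation*}
  W_i:=B^i_1+2^i\int_0^1z_i(t)\ud t
\end{equation*}
is a standard Gaussian vector independent of $\mathscr G_i$. It is a function of $(Y,U_i,B^i)$, and this triple is independent of the variables $(U_k,B^k)_{k<i}$. So $W_i$ is independent of
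\begin{equation*}
  \mathscr G_i\vee\sigma(U_k,B^k:k\in\mathscr I,\ k<i).
\end{equation*}
Every earlier $W_k$ is measurable for this $\sigma$-algebra, because $k+r\le i$. The vectors $W_i$, $i\in\mathscr I$, are therefore independent. With $Q':=I-\sum_{i\in\mathscr I}Q_{i+r}$, both
\begin{equation*}
  W:=Q'G'+\sum_{i\in\mathscr I}Q_{i+r}W_i
  \quad\text{and}\quad
  G:=Q'G'+\sum_{i\in\mathscr I}Q_{i+r}B^i_1
\end{equation*}
are standard Gaussian vectors.

Let $\mathscr F$ be generated by $\xi$, $Y$ and the $U_i$. It is independent of $G$. Given $\mathscr F$, the pair $(Q_{i+r}G,Q_{i+r}W)$ is a function of $B^i$ alone for each $i\in\mathscr I$, and the remaining pairs are $(Q_jG',Q_jG')$. Hence the pairs are conditionally independent. By \eqref{eq:zBounds} and Lemma~\ref{lem:area},
\begin{equation*}
  \E|W-G|_A^2\le\sum_{i\in\mathscr I}2^{-i-r}4^ie_i\le4\cdot2^{-r}.
\end{equation*}
Since $\xi\in T$ is $\mathscr F$-measurable, Proposition~\ref{prop:coupling} yields
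\begin{equation}\label{eq:pairUpper}
  \E\pair{W}{\xi}\le\E\big\|\E[W|\mathscr F]\big\|\lesssim2^{-\gamma r}.
\end{equation}

\emph{The correlation with $\xi$.} As $G$ is independent of $\xi$,
\begin{equation*}
  \E\pair{W}{\xi}=\sum_{i\in\mathscr I}2^i\int_0^1\E\pair{Q_{i+r}z_i(t)}{\xi}\ud t.
\end{equation*}
Orthogonality of conditional expectation gives $\E\pair{Q_{i+r}z_i(t)}{\eta_i}=\E|Q_{i+r}z_i(t)|^2$. Using \eqref{eq:copyClose} and \eqref{eq:zBounds}, we deduce
\begin{equation*}
  \E\pair{Q_{i+r}z_i(t)}{\xi}\ge\E|Q_{i+r}(\xi-\xi_{i+1})|^2-(2e_ie_{i+r})^{1/2}.
\end{equation*}
By Cauchy--Schwarz and Lemma~\ref{lem:area},
\begin{equation*}
  \sum_{i\in\Z}2^i(e_ie_{i+r})^{1/2}
  =2^{-r/2}\sum_{i\in\Z}(2^ie_i)^{1/2}(2^{i+r}e_{i+r})^{1/2}\le4\cdot2^{-r/2}.
\end{equation*}
Combining these estimates with \eqref{eq:pairUpper}, and noting that $\gamma<1/2$, we arrive at
\begin{equation*}
  \sum_{i\in\mathscr I}2^i\,\E|Q_{i+r}(\xi-\xi_{i+1})|^2\lesssim2^{-\gamma r}.
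\end{equation*}
The sum of the left side over the $r$ residue classes is $\frac12b_{r-1}$. Thus $b_{r-1}\lesssim r2^{-\gamma r}\lesssim2^{-\gamma r/2}$.
\end{proof}

\section{Subgaussian vectors of small covariance}\label{sec:small}

\begin{proof}[Proof of Comparison theorem~\ref{thm:small}]
Let $D$ be $1$-subgaussian, and put $\delta:=\E|D|_A^2$. We have $\delta\le4$, and we may assume that $\delta>0$. Choose a measurable $\xi=\xi(D)\in T$ with $\pair{D}{\xi}=\|D\|$. Observe $\xi$ as in Section~\ref{sec:channel}, with $B$ independent of $D$.

We first estimate $h_i:=\E|\E[D|\mathscr G_i]|^2$. Let $\mu$ be the law of $D$, and let $\nu$ be a probability measure with mean $u$. The variational formula for relative entropy gives
\begin{equation*}
  \mathrm{KL}(\nu\,\|\,\mu)\ge|u|^2-\log\E e^{\pair{u}{D}}\ge\tfrac12|u|^2.
\end{equation*}
Apply this to the conditional law of $D$ given $\mathscr G_i$, and average. The left side becomes the mutual information of $D$ and $(Y_u)_{u\le4^i}$. Since $Y$ depends on $D$ only through $\xi$, this is given by \eqref{eq:Duncan}. Therefore
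\begin{equation}\label{eq:info}
  h_i\le\int_0^{4^i}e(u)\ud u\le3\sum_{k<i}4^ke_k,
  \qquad
  \sum_{i\in\Z}2^{-i}h_{i+1}\le6\sum_{k\in\Z}2^ke_k\le24.
\end{equation}

Let $\Delta_i:=\xi_{i+1}-\xi_i$. As $i\to+\infty$, Lemma~\ref{lem:area} shows that $\xi_i\to\xi$ in $L^2$. As $i\to-\infty$, we have $|\E\pair{D}{\xi_i}|^2\le h_i\,\E|\xi|^2\to0$. Hence
\begin{equation*}
  \E\|D\|=\lim_{N\to\infty}\sum_{|i|\le N}\E\pair{D}{\Delta_i}.
\end{equation*}
Fix an integer $R\ge0$. Put $\Pi_k:=\sum_{j\le k}Q_j$, and split each $\Delta_i$ by means of $\Pi_{i+R}$.

For the first part, let $\zeta:=\sum_{|i|\le N}\Pi_{i+R}\Delta_i$. Martingale differences are orthogonal, and $\E|\Delta_i|^2\le e_i$, so
\begin{equation*}
  \E\pair{A^{-1}\zeta}{\zeta}\le\sum_i2^{i+R}e_i\le4\cdot2^R.
\end{equation*}
By Cauchy--Schwarz, $\E\pair{D}{\zeta}\le2(2^R\delta)^{1/2}$.

For the second part, note that $\Delta_i=\E[\xi-\xi_i|\mathscr G_{i+1}]$. Thus \eqref{eq:info} and Proposition~\ref{prop:decay} give
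\begin{align*}
  \sum_i\big|\E\pair{D}{(I-\Pi_{i+R})\Delta_i}\big|
  &\le\sum_ih_{i+1}^{1/2}\big(\E|(I-\Pi_{i+R})(\xi-\xi_i)|^2\big)^{1/2}\\
  &\le\Big(\sum_i2^{-i}h_{i+1}\Big)^{1/2}\Big(\sum_{r>R}b_r\Big)^{1/2}
  \lesssim2^{-\gamma R/4}.
\end{align*}
Altogether $\E\|D\|\lesssim(2^R\delta)^{1/2}+2^{-\gamma R/4}$. Choose $R\ge0$ so that $2^R$ is within a factor $2$ of $\delta^{-1/2}$. Then $\E\|D\|\lesssim\delta^{1/4}+\delta^{\gamma/8}\lesssim\delta^\theta$.
\end{proof}

\section{The reverse estimate}\label{sec:reverse}

By Jensen's inequality, a conditional expectation of a $1$-subgaussian vector is again $1$-subgaussian. This applies in particular to conditional expectations of $G$, for which we now prove a lower bound.

\begin{proposition}\label{prop:reverse}
Let $D=\E[G|\mathscr F]$ for some $\sigma$-algebra $\mathscr F$, and suppose that $\Cov D\ge\kappa I$ with $\kappa>0$. Then $\E\|D\|\gtrsim\kappa^{1+1/(2\theta)}$.
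\end{proposition}

\begin{proof}
Put $\Sigma:=\Cov D\le I$ and $f(G):=\E[D|G]$. The vector $f(G)$ is $1$-subgaussian. Since $\E[f(G)G^*]=\E[DG^*]=\Sigma$, its Hermite expansion starts with the linear term $\Sigma G$. For $0<\rho<1$, let
\begin{equation*}
  M_\rho f(x):=\E f\big(\rho x+\sqrt{1-\rho^2}\,G\big),\qquad
  Z:=\rho^{-1}M_\rho f(G)-\Sigma G.
\end{equation*}
The operator $M_\rho$ multiplies the Hermite component of degree $k$ by $\rho^k$. Consequently $\Cov Z\le\rho^2I$.

We claim that $Z$ is $2$-subgaussian. Nelson's hypercontractive inequality~\cite{Nel} says that $M_\rho$ is a contraction from Gaussian $L^p$ to $L^s$ when $p>1$ and $s-1=(p-1)/\rho^2$. Apply it to $e^{\varphi/p}$, where $\varphi:=\rho\pair{u}{f}$, and use Jensen's inequality:
\begin{equation*}
  \E\exp\big((s/p)M_\rho\varphi(G)\big)\le\big(\E e^{\varphi(G)}\big)^{s/p}
  \le\exp\big((s/p)\rho^2|u|^2/2\big).
\end{equation*}
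As $p\to\infty$, we have $s/p\to\rho^{-2}$. Fatou's lemma shows that $\rho^{-1}M_\rho f(G)$ is $1$-subgaussian. So is $-\Sigma G$, and the claim follows from Cauchy--Schwarz.

Comparison theorem~\ref{thm:small}, applied to $Z/2$, now gives $\E\|Z\|\le C\rho^{2\theta}$, where we may take $C\ge1$. Hence
\begin{equation*}
  \kappa\le\ell(\Sigma^2)=\E\|\Sigma G\|
  \le\rho^{-1}\E\|M_\rho f(G)\|+C\rho^{2\theta}
  \le\rho^{-1}\E\|D\|+C\rho^{2\theta}.
\end{equation*}
It remains to choose $\rho$ so that $C\rho^{2\theta}=\kappa/2$.
\end{proof}

\begin{proof}[Proof of Comparison theorem~\ref{thm:ons}]
We use van Handel's strengthening of Talagrand's theorem~\cite{vH}; see also~\cite{ST}. It provides an absolute constant $L$ such that every $1$-subgaussian vector $Z$ satisfies $\E\psi(Z/L)\le\E\psi(G)$ for all convex $\psi$. By Strassen's theorem~\cite{Str}, $X/(L\sigma)$ therefore has the law of $\E[G|\mathscr F]$ for some $\mathscr F$ on a suitable probability space. The upper bound follows from Jensen's inequality. The lower bound is Proposition~\ref{prop:reverse} with $\kappa=(L\sigma)^{-2}$.
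\end{proof}

\section{Synthesis}\label{sec:synthesis}

We now prove Comparison theorem~\ref{thm:main}. The Poincar\'e inequality will be used only through the following bound on the maximal correlation of $X$ and $X+\lambda G$, where $G$ is independent of $X$:
\begin{equation}\label{eq:maxcorr}
  \Var\big(\E[g(X+\lambda G)\,|\,X]\big)\le\tfrac12\Var g(X+\lambda G)
  \quad\text{for all bounded Borel }g.
\end{equation}

\begin{proposition}\label{prop:general}
Let $X$ be centred and square integrable, and suppose that \eqref{eq:maxcorr} holds. Then $\E\|X\|\lesssim\lambda$. If $\Cov X\ge s^2I$ with $s>0$, then also $\E\|X\|\gtrsim s(s/\lambda)^{1+1/\theta}$.
\end{proposition}

\begin{proof}
By scaling we may take $\lambda=1$. Let $\mu$ be the law of $X$, and put $Y:=X+G$. Let $X'$ be a conditionally independent copy of $X$ given $Y$, and define
\begin{equation*}
  Pf(X):=\E[f(X')|X]=\E\big[\E[f(X)|Y]\,\big|\,X\big].
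\end{equation*}
This is a Markov operator preserving $\mu$. By \eqref{eq:maxcorr} and density, conditional expectation from centred $L^2$ functions of $Y$ to those of $X$ has norm at most $2^{-1/2}$. The same holds for its adjoint. Thus $P$ has norm at most $1/2$ on the centred functions in $L^2(\mu)$.

The pairs $(X',Y)$ and $(X,Y)$ have the same law, so $G':=Y-X'$ is a standard Gaussian vector. Let $\iota(x)=x$ and $d:=\iota-P\iota$. Since $X-X'=G'-G$ and $\E[G|X]=0$, we have
\begin{equation}\label{eq:step}
  d(X)=\E[G'|X].
\end{equation}
In particular $d(X)$ is $1$-subgaussian. Jensen's inequality and the invariance of $\mu$ show that every $P^kd(X)$ is $1$-subgaussian too. The bound on $P$, applied to the functions $\pair{u}{d}$, gives $\Cov P^kd(X)\le4^{-k}I$. Moreover,
\begin{equation*}
  \sum_{k=0}^{N-1}P^kd=\iota-P^N\iota\longrightarrow\iota\qquad\text{in }L^2(\mu;\R^n).
\end{equation*}
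By Comparison theorem~\ref{thm:small},
\begin{equation*}
  \E\|X\|\le\sum_{k=0}^\infty\E\|P^kd(X)\|\lesssim\sum_{k=0}^\infty4^{-k\theta}\lesssim1.
\end{equation*}

For the lower bound, note that $\|(I-P)f\|_{L^2(\mu)}\ge\frac12\|f\|_{L^2(\mu)}$ for centred $f$. Taking $f$ linear gives $\Cov d(X)\ge\frac14s^2I$. In view of \eqref{eq:step}, Proposition~\ref{prop:reverse} applies, and
\begin{equation*}
  2\,\E\|X\|\ge\E\|d(X)\|\gtrsim s^{2+1/\theta}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Comparison theorem~\ref{thm:main}]
Let $g$ be bounded and Borel, and put $f(x):=\E g(x+\lambda G)$. Then $f$ is bounded and smooth, and $\lambda\nabla f(x)=\E[G\,g(x+\lambda G)]$. The coordinates of $G$ are centred and orthonormal, so Bessel's inequality gives
\begin{equation*}
  \lambda^2|\nabla f(x)|^2\le\Var g(x+\lambda G).
\end{equation*}
By \eqref{eq:Poincare},
\begin{equation}\label{eq:totalVar}
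  \Var f(X)\le\E\Var\big(g(X+\lambda G)\,\big|\,X\big)=\Var g(X+\lambda G)-\Var f(X).
\end{equation}
This is \eqref{eq:maxcorr}. Proposition~\ref{prop:general} gives both assertions, with $s=1$ in the isotropic case.
\end{proof}

\section{Spin systems}

Condition \eqref{eq:maxcorr} makes sense for discrete laws as well. To verify it on the cube, we replace the coordinates of $G$ in Bessel's inequality by likelihood ratios.

\begin{proof}[Proof of Comparison theorem~\ref{thm:spin}]
Let $t:=3\lambda$. For a bounded Borel function $g$, put $f(x):=\E g(x+tG)$. A translation of Gaussian measure shows that, for $x\in\{-1,1\}^n$,
\begin{equation*}
  f(x^{(i)})-f(x)=\E\big[g(x+tG)L_i\big],\qquad
  L_i:=\exp\Big(-\frac{2x_iG_i}{t}-\frac{2}{t^2}\Big)-1,
\end{equation*}
where $x_i$ and $G_i$ here denote the coordinates of $x$ and $G$. The $L_i$ are independent and centred, with variance $e^{4/t^2}-1\le8/t^2\le\lambda^{-2}$. Bessel's inequality gives
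\begin{equation*}
  \lambda^2\sum_{i=1}^n\big(f(x^{(i)})-f(x)\big)^2\le\Var g(x+tG).
\end{equation*}
Together with \eqref{eq:spinGap}, this yields \eqref{eq:totalVar}, and hence \eqref{eq:maxcorr}, with $t$ in place of $\lambda$. That condition is unchanged by translating $X$. Proposition~\ref{prop:general}, applied to $X-\E X$, completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABY} R.~Aoun, M.~Banna and P.~Youssef, \emph{Matrix Poincar\'e inequalities and concentration}, Adv. Math. \textbf{371} (2020); arXiv:1910.13797.

\bibitem{BaKa} K.~Balasubramanian and S.~Kasiviswanathan, \emph{A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures}, arXiv:2610.07728.

\bibitem{BK} P.~Bizeul and B.~Klartag, \emph{Distances between non-symmetric convex bodies: optimal bounds up to polylog}, arXiv:2510.20511.

\bibitem{BL} J.~Bourgain and M.~Lewko, \emph{Sidonicity and variants of Kaczmarz's problem}, Ann. Inst. Fourier \textbf{67} (2017); arXiv:1504.05290.

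\bibitem{Bra} S.~Brazitikos, \emph{A quantitative reverse Harg\'e inequality and applications in convex geometry}, arXiv:2612.43060.

\bibitem{CGS} G.~Chasapis, A.~Giannopoulos and N.~Skarmogiannis, \emph{Norms of weighted sums of log-concave random vectors}, Commun. Contemp. Math. \textbf{22} (2020).

\bibitem{CCSW} Y.~Chen, S.~Chewi, A.~Salim and A.~Wibisono, \emph{Improved analysis for a proximal algorithm for sampling}, Proceedings of the 35th Conference on Learning Theory, 2022.

\bibitem{Dun} T.~E.~Duncan, \emph{On the calculation of mutual information}, SIAM J. Appl. Math. \textbf{19} (1970), 215--220.

\bibitem{EKZ} R.~Eldan, F.~Koehler and O.~Zeitouni, \emph{A spectral condition for spectral gap: fast mixing in high-temperature Ising models}, Probab. Theory Related Fields \textbf{182} (2022).

\bibitem{EL} R.~Eldan and J.~Lehec, \emph{Bounding the norm of a log-concave vector via thin-shell estimates}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014; arXiv:1306.3696.

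\bibitem{GKS} A.~Garg, T.~Kathuria and N.~Srivastava, \emph{Scalar Poincar\'e implies matrix Poincar\'e}, Electron. Commun. Probab. \textbf{26} (2021); arXiv:2006.09567.

\bibitem{vH} R.~van Handel, \emph{On the subgaussian comparison theorem}, preprint.

\bibitem{HT} D.~Huang and J.~A.~Tropp, \emph{From Poincar\'e inequalities to nonlinear matrix concentration}, Bernoulli \textbf{27} (2021); arXiv:2006.16561.

\bibitem{Hyt} T.~P.~Hyt\"onen, \emph{The vector-valued nonhomogeneous $Tb$ theorem}, Int. Math. Res. Not. IMRN (2014), 451--511.

\bibitem{HV} T.~Hyt\"onen and M.~Veraar, \emph{$R$-boundedness of smooth operator-valued functions}, Integral Equations Operator Theory \textbf{63} (2009), 373--402.

\bibitem{LS} R.~S.~Liptser and A.~N.~Shiryaev, \emph{Statistics of Random Processes I}, 2nd ed., Springer, 2001.

\bibitem{MP} B.~Maurey and G.~Pisier, \emph{S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach}, Studia Math. \textbf{58} (1976), 45--90.

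\bibitem{McC} T.~R.~McConnell, \emph{Decoupling and stochastic integration in UMD Banach spaces}, Probab. Math. Statist. \textbf{10} (1989), 283--295.

\bibitem{Nel} E.~Nelson, \emph{The free Markoff field}, J. Funct. Anal. \textbf{12} (1973), 211--227.

\bibitem{PZ} R.~Pathak and N.~Zhivotovskiy, \emph{Gaussian width of convex sets via integral decompositions, projections, and the distribution of intrinsic volumes}, preprint, 2026.

\bibitem{Pi86} G.~Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Probability and Analysis (Varenna, 1985), Lecture Notes in Math. 1206, Springer, 1986, 167--241.

\bibitem{Pi17} G.~Pisier, \emph{On uniformly bounded orthonormal Sidon systems}, Math. Res. Lett. \textbf{24} (2017); arXiv:1602.02430.

\bibitem{ST} A.~Song and M.~Talagrand, \emph{A very short proof of the subgaussian convex-order comparison theorem}, arXiv:2610.07876.

\bibitem{Str} V.~Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. \textbf{36} (1965), 423--439.

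\bibitem{Tal} M.~Talagrand, \emph{Regularity of Gaussian processes}, Acta Math. \textbf{159} (1987), 99--149.

\bibitem{Zad} I.~Zadik, \emph{A Bayesian proof and interpretation of Talagrand's majorizing measure theorem}, arXiv:2605.30321.

\end{thebibliography}

\end{document}
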